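# The Loebl–Komlós–Sós conjecture for all large trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all sufficiently large $k$, every graph in which at least half of the vertices have degree at least $k$ contains every tree with $k$ edges. The proof uses anchored skew-matchings in the host graph itself and rounds them by a martingale. It does not use the regularity lemma.

## 1. Introduction

The Loebl–Komlós–Sós conjecture of 1995 [6] states that a graph in which at least half of the vertices have degree at least $k$ contains every tree with $k$ edges.

**Theorem 1.** *There is $k_0$ such that the following holds for all $k\ge k_0$. If at least half of the vertices of a nonempty graph $G$ have degree at least $k$, then $G$ contains every tree with $k$ edges.*

There is no restriction on the order of $G$ or on the degrees of the tree. We do not compute $k_0$, and we do not treat $k<k_0$.

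**Previous results.** The conjecture is known for paths [2] and for trees of diameter at most five [9]. For large $k=|G|/2$ it was proved approximately by Ajtai, Komlós and Szemerédi [1] and exactly by Zhao [13]. The two strongest general results were the following.

* Cooley [4] and Hladký and Piguet [8], building on Piguet and Stein [10], proved it for dense graphs, that is, for $k\ge q|G|$ and $|G|\ge n_0(q)$.
* Hladký, Komlós, Piguet, Simonovits, Stein and Szemerédi [7] proved an approximate version for all graphs. It assumes that $k\ge k_0(\varepsilon)$ and that $(\frac12+\varepsilon)|G|$ vertices have degree at least $(1+\varepsilon)k$.

Theorem 1 contains both. The recently proved Erdős–Sós conjecture (see [11]) concerns the average degree and does not cover this problem [12].

**Method.** We start from the key idea of Davoodi, Piguet, Řada and Sanhueza-Matamala [5]. They allocate the small pieces of a tree at random according to *skew-matchings*: fractional matchings, anchored in a neighbourhood, that load the two ends of an edge unequally. They work in the reduced graph of a dense graph. We use skew-matchings directly in a possibly sparse graph, where they define random walks.

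We round the walks by martingale reweighting, an idea used for online matchings in [3]. We also borrow the cutting of trees from [1], the separation of huge degrees from [7], counting ideas from [9, 10], and the use of paths leaving a near-extremal set from [8, 13]. The only theorems we quote are max-flow min-cut, the theorems of Hall and König, and Azuma's inequality.

**Conventions.** Suppose that Theorem 1 fails, and take counterexamples $(G,T)$ with $k\to\infty$. Asymptotic notation refers to this sequence, and we pass to subsequences freely. Any embedding of $T$ is a contradiction.

Let $L$ be the set of vertices of degree at least $k$. By deleting edges, we may assume that no two vertices of degree greater than $k$ are adjacent. A leaf of $T$ whose neighbour is mapped to $L$ may be *omitted*, since it can be added greedily at the end. The *$r$-core* of a graph is its largest subgraph of minimum degree at least $r$.

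## 2. Rounding

Let $M=\lceil\log^{20}k\rceil$. An *option* is a random sequence $(x_1,\dots,x_f)$ of vertices, with $0\le f\le M$ fixed, such that always
$$\Pr(x_j=v\mid x_1,\dots,x_{j-1})\le M/k .$$
Its *support* is the set of vertices that can occur. A family of options is *local* if every support has at most $e^M$ vertices and every vertex lies in the supports of at most $e^M$ options.

A *recipe* is a mixture of at most $M$ options. Its *load at $v$* is the expected number of occurrences of $v$. Its *load* is the maximum of this over $v$.

**Lemma 2.** *Fix a local family. In each of at most $k+1$ rounds, a player who sees the history names a recipe from this family. Suppose that the loads always sum to at most $1-1/M$. Then in each round we can select an option with the prescribed probabilities, and then a possible value of it, so that with probability $1-o(1)$ no vertex is ever repeated.*

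*Proof.* We maintain vertex weights $w$, initially all $1$. The *tests* of an option $p$ are the functions
$$u\mapsto \tfrac kM\,p(u\mid y),\qquad u\mapsto \left(\tfrac kM\right)^2p(u\mid y)\,p(x_j=v\mid y,u),$$
where $y$ is a possible initial segment, $j>|y|+1$, and $v$ is in the support. There are $e^{O(M^2)}$ of them, with values in $[0,1]$. Call $w$ *accurate* if $|\sum_u t(u)(w(u)-1)|\le k^{2/3}$ for every test $t$ of every option.

Suppose that $w$ is accurate and $0\le w\le2M$. Put $p^w(y)=p(y)\prod_iw(y_i)$, and write $\eta$ for quantities bounded by $M^{O(1)}k^{-1/3}$. By the first kind of test, summing over extensions changes the $p^w$-mass of a segment by a factor $1\pm\eta$. By the second kind,
$$\sum_{|y|=i}p^w(y)\,p(x_j=v\mid y)$$
changes by at most $\eta/k$ at each step from $i=0$ to $i=j-1$. Hence
$$p^w(x_j=v)\le w(v)\bigl(p(x_j=v)+\eta/k\bigr).$$
Sequences with a repeated vertex have total $p^w$-mass at most $M^{O(1)}/k$.

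In a round of load $\ell$, select the option $p$ as prescribed. Then sample a sequence without repetition, with probability proportional to $p^w$. The overall probability $\pi(v)$ of using $v$ satisfies
$$\pi(v)\le w(v)(\ell+k^{-5/4}).$$
Set $w(v)$ to zero if $v$ is used, and divide it by $1-\pi(v)$ otherwise. If accuracy ever fails, freeze the weights and sample all later rounds directly from the recipes.

For an unused vertex, $1/w(v)$ drops by at most $\ell+k^{-5/4}$ in a round. So $w\le 2M$ throughout. Each $w(v)$ is a martingale, and each sum $\sum_u t(u)w(u)$ has increments at most $4M^2$.

Say that an option *wakes* when its support first meets the support of an option in a named recipe. Its test sums are constant until then. Conditional on waking, Azuma's inequality shows that it violates accuracy with probability at most $\exp(O(M^2)-k^{1/4})$. At most $(k+1)Me^{2M}$ options ever wake. So with probability $1-o(1)$ accuracy persists, and then no vertex is repeated. ∎

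## 3. The setting

### The tree

Root $T$ and let $s=\lceil\log^{10}k\rceil$. Repeatedly cut off a minimal rooted subtree with more than $s$ vertices, and call its top vertex a *seed*. The root is also a seed. The components of $T$ minus the seeds are *shrubs*. A shrub is *internal* if it contains the parent of a seed, and is an *end shrub* otherwise.

Name the colour classes $A$ and $B$ so that the end shrubs hanging from $B$-seeds have total size at most that of those hanging from $A$-seeds. Make the parent of each $B$-seed a seed. Then make the root of each internal shrub hanging from a $B$-seed a seed.

All new seeds are in class $A$, and there are $O(k/s)$ seeds. Every *$B$-shrub* (a shrub hanging from a $B$-seed) is now one of the original end shrubs. So if $i$ and $b$ are the total sizes of the internal shrubs and of the $B$-shrubs, then
$$i+2b\le k.\tag{1}$$

For a shrub $F$, let $f_0$ and $f_1$ count its vertices at even and odd depth, and let $f=f_0+f_1$. Let $\lambda(F)$ count the leaves of $T$ in $F$, and let $\chi(F)$ count the seeds with parent in $F$. If $f>1$, the larger class of $F$ contains at least $|f_0-f_1|+1$ leaves of $F$. Hence
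$$\lambda(F)\ge|f_0-f_1|-\chi(F),\qquad \sum_F\chi(F)=o(k).\tag{2}$$
We call $T$ *balanced* if $\sum_F|f_0-f_1|=o(k)$, and *unbalanced* if this sum is $\Omega(k)$.

### The host

For each $u\in L$, fix a set $N^+(u)$ of exactly $k$ neighbours, its *out-neighbours*. Let $\gamma>0$ be a small constant, chosen in Section 7.

A *frame* is a pair $(\Lambda,\Sigma)$, where $\emptyset\ne\Lambda\subseteq L$ and $\Sigma$ is a disjoint union of *cells*. A cell is a set $J$, disjoint from $\Lambda$, with $\delta(G[J])\ge\gamma k$ and the following two properties.

* **(C1)** Every rooted forest with at most $(1-5\gamma)k$ vertices and a matching missing at most $\gamma k$ vertices embeds in $G[J]$, with any prescribed distinct images of its roots.
* **(C2)** $\Lambda$ lies in the $20\gamma k$-core of $G-J$.

We allow $\Sigma\ne\emptyset$ only when $T$ has a matching missing $o(k)$ vertices.

Given a frame, let $G^*$ have vertex set $(\Lambda\cup N^+(\Lambda))\setminus\Sigma$ and edges $uv$ for $u\in\Lambda$ and $v\in N^+(u)\setminus\Sigma$. Put $n=|G^*|$, so that $e(G^*)\le kn$. Let $d(v)$ be the number of *in-neighbours* of $v$, meaning vertices $u\in\Lambda$ with $v\in N^+(u)$.

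Until Section 7 we work with a frame satisfying $|\Lambda|=\Omega(n)$. Degrees and neighbourhoods refer to $G^*$ unless stated otherwise.

Pass to a subsequence on which $\frac1{kn}\sum_{\deg v>Kk}\deg v$ converges for each integer $K$. These limits decrease with $K$. Choose $\omega\to\infty$, with $\omega\le\log k$, so slowly that the expression with $K=\omega^4$ tends to their infimum. Then
$$\text{any $o(n)$ vertices of degree at most $\omega^4k$ meet $o(kn)$ edges.}\tag{3}$$
Put
$$H=\{v:\deg v>\omega k\},\qquad S=V(G^*)\setminus(\Lambda\cup H),\qquad\theta=\omega^{-6}.$$
Then $|H|=o(n)$ and $S$ is independent. Let $G_0$ be the $(k/\omega)$-core of $G^*-H$. It contains all but $o(kn)$ edges of $G^*-H$.

*Typical* means "all but $o(n)$". By (3), a property of typical vertices also holds for all but $o(k)$ of the neighbours outside $H$ of a typical vertex.

We will also use the following diagonal principle. Suppose that, for every sequence $\eta\to0$, only $o(n)$ vertices have some parameter at most $\eta k$. Then for every $\zeta>0$ there is $\delta>0$ such that at most $\zeta n$ vertices have it at most $\delta k$. By (3), the exceptions outside $H$ meet an arbitrarily small multiple of $kn$ edges when $\zeta$ is small. The same principle applies to edges.

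**Lemma 3.** *Let $\Gamma$ be a graph with all degrees between $D\ge\theta k$ and $\omega k$, and let $|U|\le k+1$. Passing from $\Gamma-U$ to its $s$-core loses at most $3\omega k^2/D$ vertices and at most $k\log^{O(1)}k$ edges.*

*Proof.* If $q$ vertices are deleted, at most $sq$ edges are deleted with them. Summing their degrees in $\Gamma$ gives $qD\le\omega k|U|+2sq$. ∎

A vertex is *safe* if its degree exceeds $\omega^4k$ and at least half of its neighbours lie in $G_0$. By Lemma 3, it always has a neighbour in the $s$-core of $G_0-U$. Thus a shrub whose root is mapped to a safe vertex can be completed greedily, whatever else has been embedded.

For $u\in\Lambda$, let $h(u)$ count the out-neighbours of $u$ that are safe or in $\Sigma$. Let $h_\Sigma(u)$ count those in $\Sigma$.

## 4. Embedding with skew-matchings

An *arc* is an oriented edge of $G_0$. A *flow* $\phi$ gives each arc a value in $[0,\omega^2/k]$. Write $\phi^+(v)$, $\phi^-(v)$ and $|\phi|$ for its outflow, inflow and total mass. It is *anchored at $c$* if all its tails lie in $N(c)$.

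A shrub will use a flow with the vertex loads $f_0\phi^++f_1\phi^-$. Up to scaling, this is an anchored skew-matching in the sense of [5].

Colour $V(G_0)$ with at most three colours. (We use one colour except in Step 3 of Section 6.) The *type* of an arc is its ordered pair of colours. A set of arcs is *thick* if, within each type, every tail has at least $\theta k$ outgoing arcs and every head has at least $\theta k$ incoming arcs.

**Lemma 4.** *Let $\phi$ be a flow of mass $\Omega(k)$ on a thick set $\Gamma$, and let $F$ be a rooted tree with at most $s$ vertices. There is a recipe whose values are homomorphic images of $F$, with the root at a tail of $\phi$. In each image, all edges, oriented from even to odd depth, go to arcs of $\Gamma$ of a single type. The load at $v$ is at most*
$$(1+o(1))\frac{f_0\phi^+(v)+f_1\phi^-(v)}{|\phi|}+o(f/k).\tag{4}$$

*Proof.* Discard the types of mass below $k/\omega$, and choose a type with probability proportional to its mass. Let $\varphi$ be the corresponding part of $\phi$. Obtain $\psi$ from $\varphi$ by adding $1/(\omega^2k)$ to every arc of $\Gamma$ of that type.

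Choose the root with distribution $\varphi^+/|\varphi|$. If an even vertex is at $u$, send each child to $v$ with probability $\psi(uv)/\psi^+(u)$. If an odd vertex is at $v$, send each child to $u$ with probability $\psi(uv)/\psi^-(v)$. All these probabilities are at most $2\omega^{10}/k$, so this is an option.

By induction on depth, the distribution of an even vertex is pointwise at most $\psi^+/|\varphi|$, and that of an odd vertex is at most $\psi^-/|\varphi|$. Finally, $\psi^\pm\le\varphi^\pm+1/\omega$. ∎

For unbalanced $T$, call a flow *admissible* if $\phi^+,\phi^-\le1$. For balanced $T$, call it admissible if $\phi^++\phi^-\le2$. The *capacity* $\kappa(c)$ is the largest mass of an admissible flow anchored at $c$.

In both cases, an admissible flow gives load at most $f/|\phi|$, up to errors whose sum over all shrubs is $o(1)$. We suppress such errors from now on.

**Lemma 5.** *Let $z\in\Lambda$ have $h:=h_\Sigma(z)=\Omega(k)$. Then none of the following holds.*

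1. *$h\ge k/2$.*
2. *$h\ge k/2-o(k)$, and $z$ lies in a subgraph of $G^*$ of minimum degree $\Omega(k)$.*
3. *$z\notin H$ and $\kappa(z)+2h\ge k+\Omega(k)$.*

*Proof.* Let $x$ be a deepest vertex of $T$ whose subtree has at least $5\gamma k+1$ vertices, and map $x$ to $z$. If this subtree has at most $15\gamma k$ vertices, map the parent of $x$ to a neighbour of $z$ in a cell. Then (C1) and (C2) embed $T$.

Otherwise, the components of $T-x$ of size at most $5\gamma k+1$ have total size at least $15\gamma k-1$. Assign the $h$ largest nontrivial components of $T-x$ (all of them, if there are fewer) to distinct neighbours of $z$ in $\Sigma$.

Suppose that one cell receives more than $(1-5\gamma)k$ vertices. Withdraw small components from it until the total size not assigned to it lies between $5\gamma k$ and $10\gamma k+1$. Again (C1) and (C2) embed $T$.

So (C1) embeds all the assigned components. Omit the singletons. The remaining components have bounded size and total size at most $\max(0,k-2h)$. In case 1 there are none. In case 2, embed them greedily. In case 3, apply Lemmas 4 and 2, with $\Gamma$ the set of all arcs. Here the near-perfect matching of $T$ ensures that these components have total imbalance $o(k)$. ∎

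For $u\in\Lambda$, let $\sigma(u)$ and $\ell(u)$ count its out-neighbours in $S\cap V(G_0)$ and in $\Lambda\cap V(G_0)$, respectively.

**Lemma 6.**

1. *A typical $u\in\Lambda$ has at most $k/2+o(k)$ neighbours in $H$.*
2. *For every sequence $\eta\to0$, only $o(n)$ vertices have $h_\Sigma\ge(\frac12-\eta)k$.*
3. *A typical $u\in\Lambda$ lies in $G_0$ and has $\sigma(u)+\ell(u)+h(u)=k-o(k)$.*

*Proof.* (1) Suppose that $\Omega(n)$ vertices outside $H$ have $(\frac12+\delta)k$ neighbours in $H$. In the bipartite graph between them and $H$, repeatedly delete $H$-vertices of degree at most $k$ and other vertices of degree below $(k+1)/2$. The first kind of deletion removes $o(kn)$ edges, so the second removes $o(n)$ vertices. Embed $T$ greedily in what remains, with its smaller class in $H$.

(2) By Lemma 5(1), each vertex of $\Lambda$ has degree at least $k/2$. The edges at any $\Omega(n)$ of them therefore contain a subgraph of minimum degree $\Omega(k)$. Apply Lemma 5(2).

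(3) A typical vertex of $\Lambda\setminus V(G_0)$ has $o(k)$ neighbours outside $H$. So (1) and (2) give $|\Lambda\setminus V(G_0)|=o(n)$. At most $k|H|$ edges arise from out-neighbourhoods of vertices of $H$. Hence, by (3), all but $o(kn)$ edges at $H$ join $G_0$ to a vertex of degree above $\omega^4k$. It follows that unsafe vertices of $H$ meet $o(kn)$ edges, which gives the equation. ∎

### Anchors

Suppose that $e(A_0,B_0)=\Omega(kn)$, where $B_0\subseteq\Lambda\setminus H$, and $A_0$ either avoids $H$ or consists of safe vertices. Passing to subsets, assume that they are disjoint and that $e(A_0,B_0)\ge2\delta kn$ for a constant $\delta>0$.

**Lemma 7.** *There are nonempty $A\subseteq A_0$ and $B\subseteq B_0$ with $\delta(G^*[A,B])\ge\delta k$, and thick sets $\Gamma_A,\Gamma_B$, such that for $X\in\{A,B\}$:*

1. *every tail of $\Gamma_X$ has at least $\theta k$ neighbours in $X$;*
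2. *for each $c\in X$, at most $\deg(c)k/\omega^4$ arcs with tail in $N(c)$ are missing from $\Gamma_X$.*

*Proof.* Start with $A_0$, $B_0$ and all arcs. Repair failures of thickness or of (1) by deleting the offending arcs. Repair failures of (2) or of the degree condition by deleting the offending vertex of $A$ or $B$.

There are $O(n)$ arc repairs. Each creates at most $\theta\omega k^2$ pairs consisting of a current $c\in X$ and a newly deleted arc of $\Gamma_X$ with tail in $N(c)$. So the vertices deleted for (2) have total degree $O(\theta\omega^5kn)=o(kn)$. The degree repairs remove at most $\delta kn$ edges. Hence some edges survive. ∎

The **first phase** embeds, from the root downwards, all seeds, all internal shrubs and any chosen end shrubs. Seeds of class $A$ go to $A$, and seeds of class $B$ go to $B$. The *anchor* of a shrub is the image of its parent seed. We use the following recipes.

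* **Seeds.** Choose uniformly among $\lceil\theta k\rceil$ fixed neighbours, on the correct side, of the parent's image. For the root, use any $\lceil\theta k\rceil$ vertices on that side. The total load is $O(1/(s\theta))=o(1)$. Seeds going to $H$ are instead chosen greedily; no recipe uses $H$.
* **Flows.** For an anchor $c\in X\setminus H$, restrict a flow anchored at $c$ to $\Gamma_X$ and apply Lemma 4. The restriction loses mass at most $k/\omega$. For a safe anchor $c$, take $\lceil\omega^2k^2\rceil$ arcs of $\Gamma_A$ with tail in $N(c)$, and give each the value $1/(\omega k)$. These arcs exist by Lemma 7(2), and they form an admissible flow of mass at least $\omega k$.
* **The anchor walk**, available when $A\subseteq L\setminus H$. Omit the leaves of $T$ in the shrub. Send every other vertex to a uniform neighbour of its parent's image in $G^*[A,B]$. The load is at most $(f-\lambda(F))/(\delta k)$.

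If the parent of a seed lies in a shrub, it has even depth in an $A$-shrub. Its image therefore has $\theta k$ neighbours in $A$, so the seed recipe is always available.

Fix the recipes in advance for each shrub and each possible anchor. The resulting family is local, since $G^*-H$ has maximum degree at most $\omega k$ and $(\omega k)^{O(s)}\le e^M$. By Lemma 2, **the first phase succeeds whenever its total load is at most $1-\Omega(1)$.**

**The rule for $B$-shrubs.** Suppose that $\kappa(c)+2h(c)\ge\kappa_Bk$ for all $c\in B$, where $\kappa_B>1/2$ is constant. After decreasing $\kappa_B$ slightly, we may treat $\kappa(c)$ or $h(c)$ as zero when it is below a small constant multiple of $k$.

Omit the singleton $B$-shrubs. *Defer* each other $B$-shrub with probability $2h(c)/(\kappa(c)+2h(c))$, where $c$ is its anchor; this is an empty option. Otherwise use a maximum admissible flow. The load is at most $f/(\kappa_Bk)$.

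There are at most $k/4$ nontrivial $B$-shrubs. By Azuma's inequality, with high probability the following holds for every integer $j\le k$: at most $j/(2\kappa_B)+o(k)$ shrubs are deferred at anchors with $h(c)\le j$. Taking the deferred shrubs in increasing order of $h(c)$, we can therefore give their roots distinct unused images that are safe or in $\Sigma$. We complete these shrubs after all the others, using safety and (C1).

**Lemma 8.** *Let $B_0\subseteq\Lambda\setminus H$ consist of vertices with $\kappa+2h\ge\kappa_Bk$, where $\kappa_B>1/2$ is constant. Then $e(A_0,B_0)=o(kn)$ in each of the following cases.*

1. *$A_0$ consists of safe vertices.*
2. *$A_0$ avoids $H$ and its vertices have $\kappa\ge\kappa_Ak$, for a constant $\kappa_A>1$ with $1/\kappa_A+1/\kappa_B<2$.*

*Proof.* In case 1, take $\kappa_A$ to be a large constant. If the conclusion fails, use flows for the $A$-shrubs and the rule above for the $B$-shrubs. The total load is at most
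$$\frac{k-b}{\kappa_Ak}+\frac b{\kappa_Bk}+o(1)\le1-\Omega(1),$$
since $0\le b\le k/2$. So $T$ embeds. ∎

## 5. Unbalanced trees

Suppose that $T$ is unbalanced, and use the frame $(L,\emptyset)$. Then $|S|\le|L|$, and vertices of $S$ have degree below $k$. By (2), there is a constant $\varepsilon>0$ such that the shrubs with $|f_0-f_1|\ge\varepsilon f$ and $\lambda(F)\ge\varepsilon f$ have total size at least $\varepsilon k$. Call these shrubs *special*.

**Lemma 9.** *Let $g:V(G^*)\to[0,1]$. Let $\rho\ge0$ be bounded and supported on vertices of $G_0$-degree at least $r$. If $\sum g+\sum\rho\le r-k/\omega$, then there is a flow with $\phi^+=\rho$ and $g+\phi^-\le1$.*

*Proof.* Each $u$ distributes $\rho(u)$ among its $G_0$-neighbours $v$ in proportion to $1-g(v)$. Every denominator is at least $\sum\rho+k/\omega$. ∎

Take a maximum flow $\mu$ from $S$ to $L\setminus H$ along edges of $G_0$, with vertex capacities $1$ and edge capacities $\omega/k$. Put $\Delta=|S|-|\mu|$. A minimum cut gives $I\subseteq S$ and $X\subseteq L\setminus H$ with the following properties, where $S'=S\setminus I$ and $L'=L\setminus(H\cup X)$.

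* The vertices of $S'$ are saturated by flow into $L'$.
* The vertices of $X$ are saturated by flow from $I$.
* All edges of $G_0$ between $I$ and $L'$ are saturated, so there are $o(kn)$ of them.

In particular, $\Delta\le|I|-|X|$, and hence
$$|L'|-|S'|\ge\Delta-o(n).\tag{5}$$
If $\Delta=o(n)$, we instead take $I=X=\emptyset$.

For $c\in L$, put $\nu(c)=\sum_{v\in N^+(c)\cap S}(1-\mu^+(v))$. Then $\sum_c\nu(c)\le k\Delta$, and $\nu(c)=o(k)$ for typical $c\in L'$.

Add to $\mu$ the reverse of its part ending in $X$. Let $\mu_c$ be the restriction of this sum to tails in $N^+(c)$. It is admissible and has no tails in $L'$. Let $Z_c$ be the set of typical out-neighbours of $c$ in $L'$. For typical $c$,
$$|\mu_c|+|Z_c|=k-\nu(c)-h(c)-o(k).$$
Suppose that typical vertices of $L'$ have $G_0$-degree at least $r-o(k)$. Apply Lemma 9 with $g=\mu_c^-$ and unit supplies on as much of $Z_c$ as it allows. This gives
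$$\kappa(c)\ge\min\{k-\nu(c)-h(c),\,r\}-o(k).\tag{6}$$

By Lemma 6 we may take $r=k/2$. Then (6) and Lemma 8(1) show that a typical $c$ with $\nu(c)\le k/2$ has $h(c)=o(k)$. This applies to $L'$, so (6) also holds with $r=k$.

For typical $c\in L'$, discard the $o(k)$ tails of $\mu_c$ in $I$. Its tails then lie in $S'\cup X$ and its heads in $L'\cup I$, so no vertex is both.

Whenever we apply Lemma 7 in this section, put $\tau=\delta/4$. A shrub with $\min(f_0,f_1)\le\tau f$ is *lopsided*. By (2), the anchor walk gives it load at most $f/(2k)$, up to a suppressed error. We use that recipe for all lopsided shrubs in the first phase.

**Step 1: $L'$ spans $o(kn)$ edges.**

Otherwise, choose $A$ and $B$ among the typical vertices of $L'$. By (6), every shrub has a recipe of load $f/k$. It suffices to improve this by a constant factor for each special shrub that is not lopsided.

Fix such a shrub and an anchor $c$, and put $x_j=f_j/f$. Let $m=|\mu_c|$ and $z=|Z_c|$, and let $m'$ be the mass of $\mu_c$ ending in $Z_c$. Thus $m+z=k-o(k)$ and $m'\le\min(m,z)$.

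Multiply the part of $\mu_c$ ending in $Z_c$ by $1+\tau\operatorname{sgn}(x_0-x_1)$, and the rest by $1+\tau$. Call the result $\mu'$. On $Z_c$ put $\rho=(1-x_1\mu'^-)/x_0\ge0$, and put $\rho=0$ elsewhere. Then $x_0(\mu'^++\rho)+x_1\mu'^-\le1$ everywhere, and
$$|\mu'|+\sum\rho=m+z+\tau(m-m')+\frac{x_1}{x_0}(z-m')+\tau m'\frac{|x_0-x_1|}{x_0}\ge\Bigl(1+\frac{\varepsilon\tau}3\Bigr)k.$$

Put $p=\delta\varepsilon\tau/8$, and scale $\mu'$ and $\rho$ down to total mass $(1-p)k$. Let $a(v)$ be the load of the anchor walk at $v$, and put
$$g=x_0(\mu'^++\rho)+x_1\mu'^-+\frac{pk}{f}\,a .$$
Since $a\le f/(\delta k)$ and $\sum a\le(1-\varepsilon)f$, we have
$$g\le1-\frac{\varepsilon\tau}8\le1-\frac{p\varepsilon}2,\qquad \sum g+x_1\sum\rho\le(1-p\varepsilon)k.$$
After rescaling, Lemma 9 gives a flow $\phi$ with $\phi^+=\rho$ and $g+x_1\phi^-\le1-p\varepsilon/2$. Use the anchor walk with probability $p$, and the flow $\mu'+\phi$ otherwise. By (4), the load is at most $(1-p\varepsilon/2)f/k$, as required.

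**Step 2: $\Delta=o(n)$.**

Suppose that $\Delta=\Omega(n)$. For $c\in X$, let $\ell'(c)=|N(c)\cap L'|$. By Step 1 and (5),
$$\sum_{c\in X}\ell'(c)\ge k|L'|-k|S'|-o(kn)\ge k\Delta-o(kn)\ge\sum_{c\in X}\nu(c)-o(kn).$$
So the vertices of $X$ with $\nu\le\ell'+o(k)$ send $\Omega(kn)$ edges to $L'$. Indeed, if those with $\nu\le\ell'$ send only $o(kn)$, then the sum of $\nu-\ell'$ over the others is $o(kn)$. Choose $B$ among the typical such vertices, and $A$ among the typical vertices of $L'$.

Consider a shrub that is not lopsided. At $c\in A$, Step 1 gives $|\mu_c|=k-o(k)$. The tails and heads of $\mu_c$ are disjoint, so the load is at most $(1-\tau)f/k$. At $c\in B$ there are two cases.

* If $c$ has $(\frac12-\frac\tau4)k$ typical neighbours in $L'$, apply Lemma 9 with $g=\rho$ the indicator of that many of them. This gives an admissible flow of that mass with disjoint tails and heads.
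* Otherwise $\nu(c)\le(\frac12-\frac\tau4)k+o(k)$, and (6) gives $\kappa(c)\ge(\frac12+\frac\tau4)k-o(k)$.

In both cases the load is at most $(1-\tau/3)\,2f/k$. By (1), the internal shrubs and $B$-shrubs have total load at most $1-\tau/3+o(1)$. We can therefore also afford to use the anchor walk on special shrubs of total size $(\delta\tau/8+o(1))k$. This omits $\Omega(k)$ leaves.

Embed the remaining end $A$-shrubs one at a time. The used set $U$ always has size at most $k-\Omega(k)$, and each of its vertices meets at most one unit of $\mu_c$. So $\Omega(k^2/\omega)$ edges of $G_0-U$ meet $N(c)$. By Lemma 3, one of them lies in the $s$-core of $G_0-U$, where the next shrub embeds greedily. Thus $T$ embeds.

**Conclusion.** Now $L'=L\setminus H$, so $e(L,S)\ge k|L|-o(kn)$. Omit at least $\varepsilon^2k/2$ leaves from one colour class of $T$. Let the remaining classes have sizes $t_1$ and $t_2$, with the neighbours of the omitted leaves in the first.

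In $G^*[L,S]$, repeatedly delete $L$-vertices of degree below $t_2$ and $S$-vertices of degree below $t_1$. This removes at most $(t_1+t_2)|L|<e(L,S)$ edges. Embed greedily in what remains, with the first class in $L$. This contradiction shows that **$T$ is balanced.**

## 6. Finding a near-extremal block

A *block* is a pair $C\subseteq W$ with
$$C\subseteq\Lambda,\qquad k/2-o(k)\le|C|\le k/2,\qquad |W|=k\pm o(k),$$
such that every vertex of $C$ misses (is nonadjacent to) only $o(k)$ vertices of $W$, and every vertex of $W$ misses only $o(k)$ vertices of $C$. To obtain a block it suffices to have $o(k^2)$ missing pairs, since we can then delete $o(k)$ vertices.

**Proposition 10.** *If $\sum_{v\notin\Lambda\cup\Sigma}\min\{1,5d(v)/k\}\le|\Lambda|$, then a block exists along a subsequence.*

We first need the dual description of capacity.

**Lemma 11.** *Let $c\notin H$.*

1. *If $\kappa(c)=O(k)$, there is a "cover" $y:V(G_0)\to\{0,1,2\}$ with $\sum y\le\kappa(c)$, such that $y(u)+y(v)\ge2$ for all but $o(k^2)$ edges $uv$ of $G_0$ meeting $N(c)$.*
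2. *Let $t,r\le k$ and $Z\subseteq N(c)\cap V(G_0)$. Suppose that each vertex of $Z$ has, in $G_0$, at least $r-o(k)$ neighbours, or at least $t-o(k)$ neighbours across the partition $(\Lambda,S)$. Then*
$$\kappa(c)\ge\min\{2|Z|,2t,r\}-o(k).$$

*Both statements remain true if flows and edges are restricted to a subgraph of $G_0$.*

*Proof.* (1) Take two copies of $V(G_0)$ with unit vertex capacities. For each edge meeting $N(c)$, put both of its arcs from the first copy to the second, with capacity $\omega/k$. Reorienting a flow in this network gives an admissible flow anchored at $c$. So a minimum cut has value at most $\kappa(c)$, and it contains $o(k^2)$ arcs. Let $y(v)$ be the number of copies of $v$ in the cut.

(2) We may assume that $\kappa(c)\le k$. Discard $o(k)$ vertices of $Z$ so that each remaining one has only $o(k)$ uncovered edges. All the following bounds hold up to $o(k)$.

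A vertex of $Z$ with $y=0$ forces $\sum y\ge2\min(t,r)$. One with $y=1$ and $r$ neighbours forces $\sum y\ge r$. Otherwise, each vertex of $Z$ with $y<2$ has $y=1$ and forces $t$ positive values on the opposite side. If such vertices occur on both sides, then $\sum y\ge2t$. If they occur on one side, then $\sum y\ge t+|Z|$. If they do not occur, then $\sum y\ge2|Z|$. ∎

Whenever we use a cover below, we likewise ignore the $o(k)$ neighbours of $c$ that are atypical or have more than $o(k)$ uncovered edges.

*Proof of Proposition 10.* Suppose that no subsequence has a block. For $u\in\Lambda$, put
$$q(u)=\sum_{v\in N^+(u)\setminus\Sigma}\frac1{\max\{d(v),k/5\}}.$$
Then $q\le5$, and by hypothesis its average over $\Lambda$ is at most $2$. Call $u$ *good* if $\sigma(u)\le0.6k$ or $q(u)\le2.1$.

If $q(u)\le2.1$, at most $0.63k$ out-neighbours outside $\Sigma$ have $d<0.3k$. Hence a typical good $u$ has a set $Z_u$ of at least $0.37k-h(u)-o(k)$ typical neighbours in $G_0$, each of which lies in $\Lambda$ or has $d\ge0.3k$.

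**Step 1: typical good vertices have $h=h_\Sigma+o(k)$.**

By Lemma 5(1), a vertex with $h\ge(\frac12+\delta)k$ has at least $\delta k$ safe neighbours. By Lemma 8(1), there are $o(n)$ such vertices for each fixed $\delta>0$. So typical vertices of $\Lambda$ have $G_0$-degree at least $k/2-o(k)$.

For typical good $u$, Lemma 11 applied to $Z_u$ now gives
$$\kappa(u)+2h(u)\ge\min\{0.6k,\;k/2+2h(u)\}-o(k).$$
Apply Lemma 8(1) to those $u$ with at least $\delta k$ safe out-neighbours.

**Step 2: a typical $u\in\Lambda$ has $\sigma(u)\ge k/2-o(k)$ or $h(u)=o(k)$.**

Suppose not. Let $x^*>0$ be the supremum of the $x$ for which, along some subsequence, $\Omega(n)$ vertices have $\sigma\le k/2-\Omega(k)$ and $h\ge xk$. Then a typical vertex of $\Lambda$ has $\sigma\ge k/2-o(k)$ or has $G_0$-degree at least $(1-x^*)k-o(k)$.

Choose a typical $u$ with $\sigma(u)\le k/2-\Omega(k)$ and $h=h(u)\ge0.9x^*k$. Lemma 11, applied to its neighbours in $\Lambda$, gives
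$$\kappa(u)+2h\ge\min\{2\ell(u),\,(1-x^*)k\}+2h-o(k)\ge k+\Omega(k).$$
As $u$ is good, this contradicts Step 1 and Lemma 5(3).

**Step 3: heavy vertices.** Fix $\zeta>0$, and call $v\notin H$ *heavy* if $d(v)\ge(\frac12+\zeta)k$. We show that only $o(kn)$ edges join good vertices to heavy ones.

First suppose that $\Omega(n)$ heavy vertices have capacity at most $k+o(k)$. Take a typical one, with cover $y$ and set $Z$ of in-neighbours. A vertex of $Z$ with $y=0$ has $G_0$-degree at most $k/2+o(k)$. It is therefore good and has $h_\Sigma\ge k/2-o(k)$, so it is atypical by Lemma 6(2). Thus $y\ge1$ on $Z$.

Since $|Z|\ge(\frac12+\zeta)k-o(k)$, some $u\in Z$ has $y(u)=1$. No such $u$ has $\sigma(u)\ge k/2-o(k)$, as that would give $\sum y\ge k/2+|Z|-o(k)$. By Step 2, each such $u$ has $G_0$-degree at least $k-o(k)$. Hence $W=\{y=1\}$ has size $k\pm o(k)$, and only $o(k)$ vertices have $y=2$. So almost all of $Z$ lies in $W$ and is almost complete to $W$. This gives a block, a contradiction.

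By the diagonal principle, all heavy vertices except an arbitrarily small multiple of $n$ therefore have capacity at least $k+\Omega(k)$. On the other hand, Step 2 and Lemma 11 give $\kappa+2h\ge k-o(k)$ for typical vertices of $\Lambda$ with $\sigma\le k/2+o(k)$. By Lemma 8(2), these vertices send $o(kn)$ edges to heavy vertices.

Now suppose that $\Omega(kn)$ edges join good vertices to heavy ones. For a sufficiently small constant $\zeta'>0$, put
$$Y=\{u\in\Lambda\cap V(G_0):\sigma(u)\ge(\tfrac12+\zeta')k\}.$$
By the previous paragraph and the diagonal principle, $\Omega(kn)$ of those edges end in vertices with at least $(\frac12+\zeta')k$ neighbours in $Y$. Choose $A$ among these vertices and $B$ among the typical good vertices. Use the three colours $Y$, $S$ and $\Lambda\setminus Y$.

At $c\in A$, let $\lceil(\frac12+\zeta')k\rceil$ neighbours in $Y$ each spread two units evenly over their $G_0$-neighbours in $S$. This is an admissible flow of mass at least $(1+2\zeta')k$. Use it for the internal shrubs.

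At $c\in B$, apply Lemma 11 to $Z_c$, with $t=0.3k$ and $r=k$, forbidding the edges inside $Y$. Step 2 verifies the hypothesis. So the rule for $B$-shrubs applies with $\kappa_B=0.59$ and with flows using no edge inside $Y$. By (1), the first phase succeeds.

Embed the end $A$-shrubs one at a time between $Y$ and $S$. Each embedded shrub has at most one colour class meeting $Y$ and at most one meeting $S$. Since $T$ is balanced, at most $k/2+o(k)$ vertices are used in each of these sets. So at every anchor $c\in A$, there remain $\Omega(k^2)$ arcs of $\Gamma_A$ of type $(Y,S)$ with unused ends and tail in $N(c)$. Lemma 3, applied to the graph of all arcs of $\Gamma_A$ of this type, lets us embed the next shrub. Thus $T$ embeds, and Step 3 follows.

**Step 4: the remaining case.**

By Steps 1 and 3, all but $o(k)$ out-neighbours of a typical good vertex lie in $\Sigma$ or have $d\le k/2+o(k)$.

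Suppose that a typical $u$ has $q(u)\le2+o(1)$ and $h=h(u)=\Omega(k)$. By Lemma 5, it has a cover with $\sum y\le k-2h+o(k)$. Let $t=|\{y=2\}|$, so that $k-2t\ge2h-o(k)$. The support of $y$ has size at most $k-2h-t+o(k)$. So at least $h+t-o(k)$ out-neighbours of $u$ have $y=0$, and they have $d\le t+o(k)$. Therefore
$$q(u)\ge\frac{2(k-h)}k+(h+t)\Bigl(\frac1{\max\{t,k/5\}}-\frac2k\Bigr)-o(1).$$
The second term is at least $3h/k$ if $t<k/5$, and at least $2h/k+2h^2/k^2-o(1)$ otherwise. Either way $q(u)\ge2+\Omega(1)$, a contradiction.

So a typical $u$ with $q(u)\le2+o(1)$ has $h(u)=o(k)$, and hence $q(u)\ge2-o(1)$. Since the average of $q$ is at most $2$, typical vertices have $q=2+o(1)$, and almost all their out-neighbours have $d=k/2\pm o(k)$. There are thus at least $2|\Lambda|-o(n)$ vertices with $d=k/2\pm o(k)$. By hypothesis, at most $|\Lambda|$ of them lie outside $\Lambda$.

Consequently a typical $u\in\Lambda$ has $G_0$-degree at least $k-o(k)$, and its set $Z(u)$ of in-neighbours has size $k/2\pm o(k)$. Lemma 11 gives $\kappa(u)\ge k-o(k)$. Lemma 8(2) then gives $\kappa(u)\le k+o(k)$ for typical $u$.

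Take a cover for such a $u$. If some vertex of $Z(u)$ has $y<2$, we obtain a block as in Step 3. Otherwise $y=2$ on almost all of $Z(u)$, and $y$ has total weight $o(k)$ elsewhere. Then almost all neighbours of $u$ outside $Z(u)$ have their neighbourhoods in $Z(u)$, up to $o(k)$ vertices, so they are not typical vertices of $\Lambda$. Thus $u$ has at least $k/2-o(k)$ neighbours in $S$, and almost all of them have neighbourhood equal to $Z(u)$ up to $o(k)$ vertices.

This holds for all typical $u$. Almost every $u'\in Z(u)$ is typical and shares almost all the $S$-neighbours of $u$. So $Z(u')$ and $Z(u)$ differ in $o(k)$ vertices. Hence $Z(u)$ is almost complete to itself and to $k/2-o(k)$ vertices of $S$. This gives a block. ∎

## 7. The exact argument

Either $T$ has $o(k)$ leaves (*few leaves*), or it has at least $\varepsilon k$ leaves for a constant $\varepsilon>0$ (*many leaves*). In the second case, by König's theorem, we may also assume that $T$ has a vertex cover of size at most $(\frac12-\varepsilon)k$ or a matching missing $o(k)$ vertices. In the first case put $\varepsilon=0.1$.

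Choose constants $0<\gamma\ll\xi\ll\alpha\ll\varepsilon$. Put $\beta=0.9$ for few leaves and $\beta=\gamma/3$ for many leaves. Define
$$\operatorname{cost}(0)=0,\qquad \operatorname{cost}(d)=\min\{1,\beta+5d/k\}\quad(d\ge1).$$
Call a frame *feasible* if
$$\sum_{v\notin\Lambda\cup\Sigma}\operatorname{cost}(d(v))\le|\Lambda|.\tag{7}$$
For few leaves, we also require $\Sigma=\emptyset$. Degrees now refer to $G$.

Let $K$ be the vertex set of the $\xi k$-core of $G$, and let $n'=|G|-|K|$. Let $\Lambda_0\subseteq K$ consist of the vertices of $L$ with at most $\alpha k/2$ neighbours outside $K$. At most $\xi kn'$ edges meet $V(G)\setminus K$, so $|L\setminus\Lambda_0|\le4\xi n'/\alpha$. Hence
$$|G|\le2|\Lambda_0|+0.05n'.$$
Vertices outside $K$ have fewer than $\xi k$ neighbours in $\Lambda_0$, so they cost at most $0.95$. Thus $(\Lambda_0,\emptyset)$ is feasible.

Choose a feasible frame with $\Lambda\subseteq\Lambda_0$ and $|\Lambda|$ minimum. It has $n\le(1+1/\beta)|\Lambda|$, so Proposition 10 gives a block $(C,W)$.

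Vertices of degree above $k$ are pairwise nonadjacent. So after deleting $o(k)$ vertices from $C$, all its vertices have degree exactly $k$. In particular, $o(k^2)$ edges go from $C$ to the outside of $W$. Put
$$R=\{u\in\Lambda:|N(u)\cap W|\ge(1-\alpha)k\},\qquad D=W\cup R.$$
Then $|D\setminus W|=o(k)$. Choose $R_0$ with $C\subseteq R_0\subseteq R$ and $|R_0|=\min\{|R|,\lceil(k+1)/2\rceil\}$. Then $|R_0\setminus C|=o(k)$, and
$$\begin{gathered}\text{each vertex of $R$ misses at most $2\alpha k$ vertices of $D$,}\\ \text{each vertex of $D$ misses at most $2\alpha k$ vertices of $R_0$.}\end{gathered}\tag{8}$$
Delete from $G$ the vertices of $R_0$ and all edges inside $D$. Let $O$ be the $20\gamma k$-core of the resulting graph.

**Lemma 12.** *$\Lambda\setminus R\subseteq V(O)$.*

*Proof.* Let $N_1$ be the set of vertices outside $D\cup V(O)$ with at least $\xi k/4$ neighbours in $D$. Any $\lceil\xi k/4\rceil$ of them would send at least $\xi^2k^2/17$ edges to $D\setminus R_0$. These edges would contain a subgraph of minimum degree at least $20\gamma k$, contradicting the definition of $O$. So $|N_1|<\xi k/4$.

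Every vertex of $K'=K\setminus(D\cup N_1)$ outside $O$ therefore has at least $\xi k/2$ neighbours in $K'$. By maximality of $O$, we get $K'\subseteq V(O)$. Finally, a vertex of $\Lambda\setminus R$ has at least $\alpha k/4$ neighbours in $K'$, since it lies in $\Lambda_0$. So it also lies in $O$. ∎

### 7.1 Many leaves

**Lemma 13.** *$T$ embeds in each of the following cases.*

1. *$T$ has a vertex cover of size at most $(\frac12-\varepsilon)k$.*
2. *$2|R_0|\ge k+1$.*
3. *A non-leaf $x$ is mapped to $R_0$. Some components of $T-x$, of total size $o(k)$, are embedded outside $R_0$ (attached to the image of $x$) or are omitted leaves. The tree $T^\circ$ left after deleting them has at most $2|R_0|-1$ vertices.*

*Proof.* Put $\delta=\varepsilon/100$, and let $T^\circ=T$ in cases 1 and 2. Here "leaf" means leaf of $T$. Let $T'$ be $T^\circ$ without these leaves. We first find a vertex cover $Q$ of $T^\circ$, containing $x$ in case 3, such that

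* $|Q|\le|R_0|$ and $|Q\cap T'|\le|R_0|-\delta k$;
* the leaves in $Q$ have distinct neighbours, all outside $Q$.

In case 1, replace each leaf in the given cover by its neighbour.

In cases 2 and 3, one colour class of $T^\circ$ contains at least $\varepsilon k/2-o(k)$ leaves. Split $T^\circ$ into two subtrees sharing a single vertex, each containing at least $\varepsilon k/7$ of these leaves. (Group the branches at a weighted centroid.) Take one colour class in the first subtree and the opposite class in the second, and add the shared vertex. The two possible choices give two vertex covers whose sizes sum to $|T^\circ|+1$. In case 3, adding $x$ to both increases the sum by at most one. So one of them has size at most $|R_0|$, and it contains at least $\varepsilon k/7$ leaves.

Keep $2\lceil\delta k\rceil$ leaves in this cover, and replace the others by their neighbours. Also replace every group of two or more kept leaves with a common neighbour by that neighbour. Drop any leaf whose neighbour is in the cover. This gives $Q$.

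If $|T'\setminus Q|>(\frac12-\delta)k$, add vertices of $T'$ to $Q$ until this is no longer so, again dropping redundant leaves. Since $|T'|\le(1-\varepsilon)k+1$, both listed properties persist.

By (8), we can greedily embed $T'$, starting from $x$ in case 3, with $Q\cap T'$ in $R_0$ and the rest in unused vertices of $D\setminus R_0$.

The unused vertices of $R_0$ number at least $\delta k$, and are at least as many as the leaves in $Q$. Consider the bipartite graph between them and the images of the neighbours of those leaves. Each of its vertices misses at most $2\alpha k$ vertices on the other side. So Hall's theorem embeds the leaves in $Q$. All other leaves have their neighbours in $R_0\subseteq L$ and can be omitted. ∎

By Lemma 13, $T$ has a matching missing $o(k)$ vertices, $R=R_0$, and
$$t:=k+1-2|R|\ge1,\qquad t=o(k).$$
Let $O'$ be the vertex set of the $\beta k$-core of $G-R$. It contains $V(O)$, and hence $\Lambda\setminus R$. It also contains $\Sigma$.

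**Every $r\in R$ has fewer than $t$ neighbours in $O'$.** Suppose not. Let $x$ be a deepest vertex of $T$ with at least $t+1$ proper descendants. Take the subtrees at its children in decreasing order of size, until their total size reaches $t+1$. The total is at most $2t+2$, and at most $t$ of them are nontrivial. Map $x$ to $r$, embed the nontrivial subtrees in $G[O']$ with their roots placed first, and omit the singletons. Then Lemma 13(3) embeds $T$.

In particular, $|W\cap O'|=o(k)$. Let $d_R(v)$ count the in-neighbours of $v$ in $R$, and put
$$E=\{v\notin R\cup O':d_R(v)\ge|R|-\gamma k\}.$$
This set differs from $W\setminus C$ in $o(k)$ vertices.

**The set $J=R\cup E$ satisfies the conditions for a cell, with $\Lambda\setminus R$ in place of $\Lambda$.** The degree condition is clear, and (C2) holds because $O$ avoids $J$.

For (C1), first map the children of the $o(k)$ roots prescribed in $R\setminus C$ to unused vertices of $C\cup E$. This is possible: each such root has $0.9k$ neighbours there, while these children and the other roots form an independent set of the forest, of size at most $k/2$.

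Now embed the rest greedily, alternating between $C$ and $E$. The vertices sent to either side form an independent set. By the matching assumption, they number at most $(\frac12-2\gamma)k$. Each side has size at least $k/2-o(k)$, and each vertex misses at most $\gamma k$ vertices of the other side. This proves (C1).

Pass to $(\Lambda\setminus R,\Sigma\cup J)$. For every $v\notin R\cup O'$, its contribution to (7) drops by at least $d_R(v)/|R|$. For $v\in E$, it drops by $1$. Any other such $v$ has fewer than $\beta k$ neighbours in $\Lambda\setminus R$, so its cost drops by at least
$$\min\{1-6\beta,\;5d_R(v)/k\}\ge d_R(v)/|R|.$$
Here we used $d_R(v)/|R|\le1-2\gamma=1-6\beta$.

Each $r\in R$ has at least $k-(|R|-1)-(t-1)=|R|+1$ out-neighbours outside $R\cup O'$. So the total cost drops by at least $|R|+1$. As it remains nonnegative, $\Lambda\setminus R$ is nonempty. We have found a smaller feasible frame, a contradiction.

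### 7.2 Few leaves

Here $\Sigma=\emptyset$. Put
$$j_1=\max\{0,\lfloor(k+1)/2\rfloor-|R_0|\},\qquad j_2=\max\{0,k-|D|\}.$$
Both are $o(k)$. A *link* is a path of length at most two from $R$ to $\Lambda\setminus R$. An *ear* is a path $rvr'$ with $r,r'\in R$ and $v\notin D$.

**There are $m=o(k)$ links and $e=o(k)$ ears, all disjoint, with**
$$j_1\le5m,\qquad j_2\le3m+e.\tag{9}$$

Take a maximal family of $m$ disjoint links, with vertex set $P$. If $m\ge j_1+j_2$, keep exactly $j_1+j_2$ of them and take no ears. So assume $m<j_1+j_2$.

Put $\Lambda'=\Lambda\setminus(R\cup P)$ and $N=N^+(R\setminus P)\setminus(R\cup P)$. By maximality, $N$ avoids $\Lambda$, and no vertex of $N\cup(R\setminus P)$ has a neighbour in $\Lambda'$. Write $c(N)=\sum_{v\in N}\operatorname{cost}(d(v))$.

The total cost for $\Lambda'$ is at most $|\Lambda|-c(N)+|P|$. By minimality it is at least $|\Lambda'|\ge|\Lambda|-|R|-|P|$, and this also holds if $\Lambda'$ is empty. Hence
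$$c(N)\le|R|+6m.\tag{10}$$

The cost of $v\in N$ is at least the fraction of vertices of $R\setminus P$ that have $v$ as an out-neighbour. So $c(N)\ge k+1-|R|-3m$. With (10), this gives $j_1\le5m$.

If $j_2>3m$, choose disjoint ears avoiding $P$ greedily. Suppose that we get stuck at $e<j_2-3m$. Every vertex of $R$ has at least $j_2+1$ out-neighbours outside $D$. So each vertex of $R$ on no link or ear has two out-neighbours outside $D$ on no link or ear. By maximality, these pairs are disjoint. Thus $c(N)\ge1.8(|R|-o(k))$, contradicting (10). This proves (9).

**The embedding.** Let $T_1,T_2$ be the colour classes of $T$, with $|T_1|\le|T_2|$. Omit a leaf in $T_2$, and root the remaining $k$-vertex tree at its neighbour. The root will be mapped to $R_0$.

Since there are $o(k)$ leaves, all but $o(k)$ vertices can be covered by disjoint descending paths that avoid the root, each consisting of $100$ vertices of degree two. Call these paths *marked*.

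Choose the $m$ marked paths with the deepest top vertices. Every marked path below a chosen one is also chosen. On each topmost chosen path, embed a separate link, starting in $R$ at whichever of the third and fourth vertices is in $T_1$. By Lemma 12, the link ends in $O$. Embed everything below it greedily in $O$, avoiding all links and ears. This uses $o(k)$ vertices in total. Embed each ear in the middle of a separate unchosen marked path, with its ends in $T_1$.

Each chosen path has $90$ consecutive vertices embedded in $O$, and $O$ has no edge inside $D$. So at least $45m$ vertices of $T_1$ lie outside $R_0$, and at least $45m+e$ vertices lie outside $D$. At most $m$ vertices of $T_2$ lie in $R_0$. By (9), there are disjoint sets of unused vertices $V_1\subseteq R_0$ and $V_2\subseteq D$ whose sizes equal the numbers of unplaced vertices in the two classes.

Using (8), greedily place, from the top down, the $o(k)$ unplaced vertices that are not interior to marked paths. Send $T_j$ to $V_j$. Call the remaining vertices *free*. They and their neighbours have degree two, and each class has $k/2-o(k)$ of them.

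Extend the map bijectively, respecting the classes, so that as few edges as possible go to nonedges. Suppose that some edge goes to a nonedge. It has a free end $x$. By (8), for all but at most $10\alpha k$ free vertices $x'$ in the class of $x$, exchanging the images of $x$ and $x'$ makes every edge at $x$ or $x'$ correct. This contradicts minimality.

So $T$ embeds in every case, and Theorem 1 is proved. ∎
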